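\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{Example}{Example}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Simple spectrum and minimal self--joinings for von Neumann flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a special flow over an arbitrary irrational rotation, under a piecewise absolutely continuous function with non--zero sum of jumps. We prove that its spectral multiplicity is at most the number of jumps. In particular, von Neumann's weakly mixing flows with one jump have simple spectrum. With several jumps the spectrum is simple for almost every rotation. We also show that, for every irrational rotation, these flows are mildly mixing, and that they have minimal self--joinings when the jumps are rationally independent.
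\end{abstract}

\section{Introduction}
A unitary flow is determined up to isomorphism by its maximal spectral type and its multiplicity function. This paper concerns the second of these invariants for the weakly mixing flows constructed by von Neumann \cite{vN} in 1932.

Let $Tx=x+\alpha$ be an irrational rotation of $\T=\R/\Z$ and let $f:\T\to\R$ be piecewise absolutely continuous, with $\inf f>0$. Denote the discontinuities of $f$ by $\xi_1,\ldots,\xi_p$ and put
\[d_j=f(\xi_j-)-f(\xi_j+),\qquad S=\sum_{j=1}^pd_j=\int_\T f'(x)\,dx.\]
If $S\neq0$, the special flow $T^f$ is called a {\em von Neumann flow}. Such flows are weakly mixing (\cite{vN}; see \cite{ILM} for this regularity) and, by a theorem of Kochergin \cite{Ko}, they are not mixing. Their maximal spectral type is singular by the work of Fr\k{a}czek and Lema\'nczyk \cite{FL0}.

Their multiplicity has remained unknown, even for a linear roof function. It cannot be bounded by the rank in the usual way, since Kanigowski and Solomko \cite{KS} proved that von Neumann flows with one discontinuity have infinite rank. They left open whether the multiplicity is finite, and its determination is Question~4 in the survey of Kanigowski and Lema\'nczyk \cite{KL}. The closest earlier result is due to Guenais \cite{Gu}. It bounds the multiplicity of the weighted operators $\varphi\mapsto e^{i\theta f}\varphi\circ T$ by a quantity which grows with $|\theta|$.

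Our main result, proved in Section~\ref{secmult}, is the following.

\begin{Th}\label{main}
For every irrational $\alpha$, the maximal spectral multiplicity of a von Neumann flow is at most the number $p$ of discontinuities of the roof function. In particular, every von Neumann flow with one discontinuity has simple spectrum.
\end{Th}

For most flows with several discontinuities we also obtain the exact value.

\begin{Th}\label{simple}
A von Neumann flow has simple spectrum in each of the following cases:
\begin{enumerate}
\item[(i)] $\alpha$ has unbounded partial quotients and $\sum_j\vep_jd_j\neq0$ for every non--zero $(\vep_j)\in\{-1,0,1\}^p$;
\item[(ii)] $\alpha$ belongs to a set of full measure which depends only on $(\xi_1,\ldots,\xi_p)$;
\item[(iii)] $(\xi_1,\ldots,\xi_p)$ belongs to a set of full measure which depends only on $\alpha$.
\end{enumerate}
\end{Th}

We do not know whether the spectrum is simple in all the remaining cases.

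When $\alpha$ has bounded partial quotients, Fr\k{a}czek and Lema\'nczyk proved that von Neumann flows are mildly mixing \cite{FL1} and found flows with minimal self--joinings among them \cite{FL2}. Together with Lesigne \cite{FLL} they obtained mild mixing, for the same rotations, under certain functions with $S=0$. Both proofs of mild mixing go through Ratner's property, and this is where the assumption on $\alpha$ is needed. For von Neumann flows we remove that assumption.

\begin{Th}\label{msj}
For every irrational $\alpha$, every von Neumann flow is mildly mixing. If $d_1,\ldots,d_p$ are linearly independent over $\Q$, then the flow has minimal self--joinings of all orders. It is then prime and its centralizer is $\{T^f_t:t\in\R\}$.
\end{Th}

\begin{Example}
Let $f(x)=a+b\{x\}$ with $a,b>0$ and let $\alpha$ be any irrational number. Then $T^f$ has simple singular spectrum and minimal self--joinings, although its rank is infinite.
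\end{Example}

To prove Theorem~\ref{main} we look at the oscillations of a matrix of spectral measures at a small scale. Since $S\neq0$, an integration by parts expresses them as a sum of $p$ matrices of rank one, one for each discontinuity. (Integration by parts is the classical route to Lebesgue spectrum for continuous cocycles of non--zero degree, see \cite{ILR}; there the boundary terms are absent.) The weak limits found in \cite{FL0} show that the oscillations do not die out. It follows that the matrix of densities has rank at most $p$.

Theorem~\ref{simple} is proved in Section~\ref{secsimple}, mainly by a periodic approximation in the spirit of Katok and Stepin \cite{KaSt}, with a period that depends on the orbit. Theorem~\ref{msj} is proved in Sections~\ref{secmm} and~\ref{secmsj}. In Section~\ref{sectorus} we apply the results to the singular flows on the two--torus studied in \cite{FL2,FLL}.

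\section{Basic definitions and notation}
\subsection{Special flows and joinings}
Throughout the paper $T^f$ is a von Neumann flow and $f$ is right--continuous. After a linear change of time we may assume that $\int f=1$. We put $a=\inf f$ and write
\begin{equation}\label{dec}
f=f_0+\sum_{j=1}^pd_jf_j,\qquad f_j(x)=\{x-\xi_j\}-\tfrac12,
\end{equation}
so that $f_0$ is absolutely continuous on $\T$ and $\int f_0=1$. For a function $h$ on $\T$ define $h^{(n)}$, $n\in\Z$, by $h^{(0)}=0$ and $h^{(n+1)}=h^{(n)}+h\circ T^n$. If $h$ is Riemann integrable, then $h^{(n)}/n\to\int h$ uniformly.

The flow acts on $\T^f=\{(x,s):0\le s<f(x)\}$, with Lebesgue measure $\mu$, by
\[T^f_t(x,s)=(T^nx,\,s+t-f^{(n)}(x)),\quad\text{where } f^{(n)}(x)\le s+t<f^{(n+1)}(x).\]
Put $U_t\Phi=\Phi\circ T^f_t$. We also use the horizontal translations $H_h(x,s)=(x+h,s)$, defined outside a set of measure $O(|h|)$.

The flow is {\em mildly mixing} \cite{FW} if $U_{t_n}\Psi\to\Psi$ in $L^2(\mu)$, with $t_n\to+\infty$, is possible only for constant $\Psi$. A {\em self--joining} of order $k$ is a measure on $(\T^f)^k$ which is invariant under the diagonal action and has all marginals equal to $\mu$. It is {\em off--diagonal} if it is the image of $\mu$ under a map $z\mapsto(T^f_{t_1}z,\ldots,T^f_{t_k}z)$. The flow has {\em minimal self--joinings} if every ergodic self--joining is a product of off--diagonal ones. Such a flow has no non--trivial proper factor and commutes only with its own time maps \cite{dJR}.

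\subsection{Continued fractions}
Let $p_n/q_n$ be the convergents of $\alpha$, put $\alpha_n=q_n\alpha-p_n$, and write $\|t\|$ for the distance from $t$ to $\Z$. We have $q_{n+2}\ge2q_n$ and
\[\frac1{2q_{n+1}}<|\alpha_n|<\frac1{q_{n+1}},\qquad \|l\alpha\|\ge|\alpha_n|\ \text{ for }0<|l|<q_{n+1}.\]
Thus $q_n$ consecutive points of an orbit are $1/(2q_n)$--separated. Hence, for fixed $C$ and every finite measure $\nu$ on $\T$,
\begin{equation}\label{count}
\sum_{|l|\le Cq_n}\nu([T^lx-\delta,T^lx+\delta])=O\big((1+q_n\delta)\,\nu(\T)\big).
\end{equation}

\begin{Lemma}\label{dk}
(i) If $h$ has bounded variation, then $|h^{(q_n)}-q_n\int h|\le\var h$. If $h$ is absolutely continuous, the left side tends to zero uniformly.

(ii) If $h\in L^1(\T)$ and $C>0$, then $\int_x^{x+\delta}h^{(l)}-l\delta\int h\to0$ as $n\to\infty$, uniformly in $x\in\T$, $0\le l\le Cq_n$ and $|\delta|\le C/q_n$.
\end{Lemma}
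\begin{proof}
The first assertion is the Denjoy--Koksma inequality \cite{He}. The second follows from it on approximating $h$ in variation by trigonometric polynomials. Part (ii) holds for continuous $h$ by unique ergodicity, and by (\ref{count}) the expression considered is $O(\|h\|_{L^1})$.
\end{proof}

We will need the following known facts. The second one is Proposition~4.1 of \cite{FL0} combined with Lemma~\ref{dk}(i).

\begin{Prop}\label{known}
The flow $T^f$ is weakly mixing. Along a subsequence, $U_{q_n}\to\int U_{-t}\,dP(t)$ weakly, where $P$ is a compactly supported probability measure on $\R$. The maximal spectral type of $T^f$ is singular.
\end{Prop}

\subsection{Spectral multiplicity}\label{subspec}
For $\Phi,\Psi\in L^2(\mu)$ define $\sigma_{\Phi,\Psi}$ by $\langle U_t\Phi,\Psi\rangle=\int e^{-i\theta t}\,d\sigma_{\Phi,\Psi}(\theta)$. By weak mixing these measures have no atoms outside $0$.

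Fix a smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in $(0,a)$, and put $(\varphi\otimes\chi)(x,s)=\varphi(x)\chi(s)$. Then
\begin{equation}\label{name}
U_t(\varphi\otimes\chi)(x,s)=\sum_{n\in\Z}\varphi(T^nx)\chi(s+t-f^{(n)}(x)).
\end{equation}
The closed invariant subspace $\mathcal H$ generated by the functions $\varphi\otimes\chi$, $\varphi\in C^1(\T)$, is all of $L^2(\mu)$. Indeed, the operator $Q=\int\chi(t)U_{-t}\,dt$ is injective, because its symbol is entire and does not vanish at $0$. For every continuous $\chi_1$ supported in $(0,a)$, (\ref{name}) gives
\[Q(\varphi\otimes\chi_1)=\int\chi_1(t)U_{-t}(\varphi\otimes\chi)\,dt\in\mathcal H.\]
Since $Q$ commutes with the projection onto $\mathcal H$, we get $\varphi\otimes\chi_1\in\mathcal H$. Finally, the images of $\T\times(0,a)$ under the flow cover $\T^f$.

Given finitely many $\varphi_1,\ldots,\varphi_\ell\in C^1(\T)$, put $\Phi_k=\varphi_k\otimes\chi$ and
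\[\mathbf\Phi=(\Phi_1,\ldots,\Phi_\ell)^{\top},\quad \Sigma=(\sigma_{\Phi_k,\Phi_{k'}})_{k,k'},\quad\sigma=\operatorname{tr}\Sigma,\quad M=d\Sigma/d\sigma.\]
By the spectral theorem, the multiplicity of $T^f$ is at most $r$ if $\rank M\le r$ $\sigma$--a.e.\ for every such family. The eigenvalue $0$ is simple, so any countable set of values of $\theta$ may be ignored here.

Let $s_r(X)$ be the distance from a matrix $X$ to the set of matrices of rank at most $r$. This function is $1$--Lipschitz, and $s_r(cX)=|c|s_r(X)$ for $c\in\C$. For $K\in L^1(\R)$ put $K_N(\theta)=NK(N\theta)$.

\begin{Lemma}\label{crit}
Let $K\in L^1(\R)$ and $N_n\to\infty$. Let $I$ be a compact interval, $\Theta_n\subset I$ Borel sets, and $u$ a Borel function which is positive $\sigma$--a.e.\ on $I$. Assume that
\begin{enumerate}
\item[(a)] $\int_{\Theta_n}s_r(K_{N_n}*\Sigma)\,d\theta\to0$;
\item[(b)] $\liminf_n\int_{\Theta_n}g\,|K_{N_n}*\sigma|\,d\theta\ge\int gu\,d\sigma$ for every continuous $g\ge0$ supported in $I$.
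\end{enumerate}
Then $\rank M\le r$ $\sigma$--a.e.\ in the interior of $I$.
\end{Lemma}
\begin{proof}
Let $M_1$ be a continuous matrix function with compact support. By uniform continuity, $K_N*(M_1\sigma)-M_1\cdot(K_N*\sigma)\to0$ in $L^1(\R)$. Therefore (a) gives
\[\limsup_n\int_{\Theta_n}s_r(M_1)\,|K_{N_n}*\sigma|\,d\theta\le\|K\|_{L^1}\|M-M_1\|_{L^1(\sigma)}.\]
By (b), the right side also bounds $\int g\,s_r(M_1)u\,d\sigma$ for every continuous $0\le g\le1$ supported in $I$. Let $M_1\to M$ in $L^1(\sigma)$ and almost everywhere. Fatou's lemma gives $\int g\,s_r(M)u\,d\sigma=0$.
\end{proof}

\section{Singular flows on two--torus}\label{sectorus}
Let $H:\R^2\to\R$ be smooth, with $H(x+m,y+n)=H(x,y)+m\gamma_1+n\gamma_2$ for $m,n\in\Z$ and with $\gamma_1/\gamma_2$ irrational. Assume that $H$ has critical points, that they are non--degenerate, and that the critical values are distinct. By \cite{Ar}, the Hamiltonian field $X_H$ divides $\T^2$ into an ergodic component $EC$ and discs $B_1,\ldots,B_p$, called traps. Each trap is bounded by a loop through a saddle.

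Let $g\ge0$ be a smooth function on $\T^2$ which vanishes exactly at these $p$ saddles. Put
\[X=X_H/g,\qquad\omega_X(Y)=\frac{\langle X,Y\rangle}{\langle X,X\rangle},\qquad d_j=-\int_{\partial B_j}\omega_X.\]
It is shown in \cite{FL2} (see also Section~3 of \cite{FLL}) that the flow of $X$ on $EC$ is isomorphic to a special flow over the rotation by $\gamma_1/\gamma_2$. Its roof function is piecewise absolutely continuous with jumps $d_1,\ldots,d_p$, and $\sum_jd_j=\int_{EC}d\omega_X$. Theorems~\ref{main} and~\ref{msj} therefore give the following.

\begin{Cor}
If $\int_{EC}d\omega_X\ne0$, then the flow of $X$ on $EC$ is mildly mixing and its spectral multiplicity is at most the number of traps. If moreover there is only one trap, then it has simple spectrum and minimal self--joinings.
\end{Cor}

\section{The bound on the multiplicity}\label{secmult}
Fix a compact interval $I$ with $0\notin I$, and $\varphi,\psi\in C^1(\T)$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the norms of $L^1(I)$ and $L^2(I)$. If the real numbers $t_n$ are $a$--separated, then by \cite{MV}
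\begin{equation}\label{sieve}
\Big\|\sum_nb_ne^{i\theta t_n}\Big\|_2^2\le\Big(|I|+\frac{2\pi}a\Big)\sum_n|b_n|^2.
\end{equation}
For $N\ge1$ and $\theta\in I$ put $z=\theta+i/N$ and
\begin{align*}
E_n(x)&=e^{izf^{(n)}(x)}\varphi(T^nx)\overline{\psi(x)},&
G_{\varphi,\psi}&=\sum_{n\ge1}\int E_n(x)\,dx,\\
A_\varphi(y)&=\sum_{m\ge1}e^{izf^{(m)}(y)}\varphi(T^my),&
B_\psi(y)&=\sum_{l\ge0}e^{izf^{(l)}(T^{-l}y)}\overline{\psi(T^{-l}y)}.
\end{align*}
All of these are functions of $\theta$. Since $|e^{izf^{(n)}}|\le e^{-an/N}$, (\ref{sieve}) and Minkowski's inequality give
\begin{equation}\label{sqrt}
\|A_\varphi(y)\|_2+\|B_\psi(y)\|_2+\|G_{\varphi,\psi}\|_2=O(\sqrt N)
\end{equation}
uniformly in $y$. The same bound holds for the left limits $A_\varphi(y-)$. For $h\in L^1(\T)$ put
\[L_N(h)=\frac1N\sum_{n\ge1}\int h^{(n)}(x)E_n(x)\,dx.\]

\begin{Lemma}\label{mean}
If $\int h=0$, then $\|L_N(h)\|_1\to0$ as $N\to\infty$.
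\end{Lemma}
\begin{proof}
Expand $h^{(n)}=\sum_{l<n}h\circ T^l$ and substitute $y=T^lx$, $m=n-l$. This gives
\[L_N(h)=\frac1N\int h(y)A_\varphi(y)B_\psi(y)\,dy.\]
By (\ref{sqrt}) and the Cauchy--Schwarz inequality, $\|L_N(h)\|_1=O(\|h\|_{L^1})$ uniformly in $N$. If $h=g\circ T-g$ with $g$ bounded, then the functions $h^{(n)}$ are uniformly bounded, and (\ref{sieve}) gives $\|L_N(h)\|_2=O(N^{-1/2})$. Such $h$ are dense among the integrable functions of zero mean.
\end{proof}

In the rest of this section
\begin{equation}\label{kernel}
K(\theta)=\frac1{2\pi}\int_0^\infty te^{-t}e^{i\theta t}\,dt=\frac1{2\pi(1-i\theta)^2}.
\end{equation}
Let $R(t)=\int\chi(s+t)\chi(s)\,ds$ and $w(z)=\frac1{2\pi}\int R(t)e^{izt}\,dt$.

\begin{Prop}\label{finrank}
As $N\to\infty$,
\[K_N*\sigma_{\varphi\otimes\chi,\psi\otimes\chi}-\frac{w(z)}{izSN}\sum_{j=1}^p(1-e^{-izd_j})A_\varphi(\xi_j-)B_\psi(\xi_j)\longrightarrow0\quad\text{in }L^1(I).\]
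\end{Prop}
\begin{proof}
By (\ref{name}) and (\ref{kernel}),
\[K_N*\sigma_{\varphi\otimes\chi,\psi\otimes\chi}(\theta)=\frac1{2\pi N}\int_0^\infty te^{izt}\sum_{n\in\Z}\int\varphi(T^nx)\overline{\psi(x)}R(t-f^{(n)}(x))\,dx\,dt.\]
The function $R$ is supported in $(-a,a)$. So the terms with $n<0$ vanish and the term with $n=0$ is $O(1/N)$. For $n\ge1$ substitute $t=f^{(n)}(x)+t'$. These terms add up to
\[w(z)L_N(f)+\frac{w'(z)}{iN}G_{\varphi,\psi}.\]
The last summand is negligible by (\ref{sqrt}). The function $f-f'/S$ has zero mean, so Lemma~\ref{mean} gives
\begin{equation}\label{half}
K_N*\sigma_{\varphi\otimes\chi,\psi\otimes\chi}-\frac{w(z)}SL_N(f')\to0\quad\text{in }L^1(I).
\end{equation}

Each $E_n$ is piecewise absolutely continuous on the circle, hence
\begin{equation}\label{parts}
\int E_n'(x)\,dx=\sum_x\big(E_n(x-)-E_n(x+)\big).
\end{equation}
The left sides sum over $n\ge1$ to $izNL_N(f')+G_{\varphi',\psi}+G_{\varphi,\psi'}$. To compute the right sides put $v=e^{izf}$. By telescoping, $E_n(x-)-E_n(x+)$ equals
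\[\overline{\psi(x)}\varphi(T^nx)\sum_{l=0}^{n-1}\Big(\prod_{0\le k<l}v(T^kx)\Big)\big(v(T^lx-)-v(T^lx)\big)\prod_{l<k<n}v(T^kx-).\]
The $l$th term vanishes unless $T^lx=\xi_j$ for some $j$. In that case its middle factor is $(1-e^{-izd_j})v(\xi_j-)$. Summing (\ref{parts}) over $n$, with $m=n-l$, we obtain
\[izNL_N(f')+G_{\varphi',\psi}+G_{\varphi,\psi'}=\sum_{j=1}^p(1-e^{-izd_j})A_\varphi(\xi_j-)B_\psi(\xi_j).\]
As in (\ref{sqrt}), the two terms $G$ have norm $O(\sqrt N)$. Together with (\ref{half}) this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Sigma$, $\sigma$, $M$ be as in Section~\ref{subspec}. We apply Lemma~\ref{crit} with $r=p$, $\Theta_n=I$ and $N_n=q_n$, along the subsequence from Proposition~\ref{known}.

In Proposition~\ref{finrank} each of the $p$ summands is the product of a factor independent of $\psi$ and a factor independent of $\varphi$. So $K_N*\Sigma$ is, up to $o(1)$ in $L^1(I)$, a sum of $p$ matrix functions of rank at most one. This is condition (a).

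Put $\widehat P(\theta)=\int e^{i\theta t}\,dP(t)$. By Proposition~\ref{known}, $e^{-i\theta q_n}\to\widehat P$ weakly in $L^2(\sigma)$. Let $g\ge0$ be continuous and supported in $I$, and let $h$ be continuous with $|h|\le1$. Since $\int K(\theta)e^{-i\theta}\,d\theta=e^{-1}$, we have
\[\int gh\,e^{-i\theta q_n}(K_{q_n}*\sigma)\,d\theta=e^{-1}\int gh\,e^{-i\theta q_n}\,d\sigma+o(1)\longrightarrow e^{-1}\int gh\widehat P\,d\sigma.\]
Taking the supremum over $h$ gives (b) with $u=e^{-1}|\widehat P|$. The function $\widehat P$ is entire and $\widehat P(0)=1$, so $u>0$ $\sigma$--a.e. Hence $\rank M\le p$ $\sigma$--a.e.\ on $I$. Since $I$ is an arbitrary compact interval avoiding $0$, the proof is complete.
\end{proof}

\section{Simple spectrum}\label{secsimple}
We keep the notation of Section~\ref{subspec}. We first treat rotations with unbounded partial quotients.

\begin{Prop}\label{unb}
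Suppose that along a subsequence $q_n\alpha_n\to0$ and $q_n\xi_j\to u_j$ in $\T$ for $j=1,\ldots,p$. Let $0\le v_1<\ldots<v_r<1$ be the distinct points among the $u_j$, and put $D_k=\sum_{u_j=v_k}d_j$. If $\sum_k\vep_kD_k\neq0$ for every non--zero $(\vep_k)\in\{-1,0,1\}^r$, then $T^f$ has simple spectrum.
\end{Prop}

The idea is that for times of order $q_n$ the phase space consists of $r$ bands of almost periodic orbits. Within a band the orbits differ only by a dilation of time. Hence at scale $1/q_n$ the measure $\Sigma$ looks like a step function, and some of its steps have rank one.

\begin{proof}
Write $q=q_n$, $v_{r+1}=v_1+1$, $V_k=(v_k,v_{k+1})$ and
\[F(v)=\sum_{k=1}^rD_k\big(\{v-v_k\}-\tfrac12\big).\]
The function $F$ has slope $S$ on each $V_k$, and $F(v_k-)-F(v_k+)=D_k$.

\smallskip
{\em Step 1: a periodic model.} If $\|q(x-\xi_j)\|>q|\alpha_n|$, then comparison with the rotation by $p_n/q$ gives $f_j^{(q)}(x)=\{q(x-\xi_j)\}-\frac12+O(q|\alpha_n|)$. By (\ref{dec}) and Lemma~\ref{dk}(i),
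\begin{equation}\label{period}
f^{(q)}(v/q)=q+F(v)+o(1).
\end{equation}
Here and in the rest of this step the errors are uniform for $v$ in compact subsets of $V_k$.

Let $x_k=(v_k+v_{k+1})/(2q)$ and $\tau_k=f^{(q)}(x_k)$. Let $\Omega_k:\R\to\C^\ell$ be the $1$--periodic function with $\Omega_k(s)=\mathbf\Phi(T^f_{s\tau_k}(x_k,0))$ for $0\le s<1$. For large $n$ and $0\le l<q$ there is no discontinuity of $f$ between $T^l(v/q)$ and $T^lx_k$, as one sees by multiplying by $q$. Also $f^{(l)}(x_k)/\tau_k=l/q+o(1)$ uniformly in $l$. Hence Lemma~\ref{dk}(ii) and (\ref{period}) give
\[f^{(l)}(v/q)=f^{(l)}(x_k)+\frac lqS(v-qx_k)+o(1)=(q+F(v))\frac{f^{(l)}(x_k)}{\tau_k}+o(1).\]
The map $T^q$ changes $v$ by $q\alpha_n=o(1)$. Since $\chi$ and the functions $\varphi_1,\ldots,\varphi_\ell$ are uniformly continuous, (\ref{name}) shows that for every fixed $C$
\begin{equation}\label{model}
\mathbf\Phi(T^f_t(v/q,0))=\Omega_k\Big(\frac t{q+F(v)}\Big)+o(1)\quad\text{uniformly for }0\le t\le Cq.
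\end{equation}

\smallskip
{\em Step 2: comparison of spectral measures.} Choose $v\in(v_1,v_1+1)$ and $\omega\in[0,1)$ uniformly and independently. Let $k$ be such that $v\in V_k$, and consider the stationary process $Y(t)=\Omega_k(\omega+t/(q+F(v)))$. Write $\Omega_k(s)=\sum_mc_{k,m}e^{-2\pi ims}$. The matrix spectral measure of $Y$ is
\[\widetilde\Sigma=\sum_{k,m}c_{k,m}c_{k,m}^*\,\nu_{k,m},\]
where $\nu_{k,m}$ is the image of Lebesgue measure on $V_k$ under $v\mapsto2\pi m/(q+F(v))$.

Let $J=(v_1/q,(v_1+1)/q)$. The map $(x,t)\mapsto T_t^f(x,0)$, with $x\in J$ and $0\le t<f^{(q)}(x)$, sends Lebesgue measure to a measure on $\T^f$ with density $\sum_{l<q}\mathbf 1_{T^lJ}$. This density tends to $1$ in $L^1$. By (\ref{model}), for fixed $C$ we can therefore couple the processes $U_t\mathbf\Phi$ and $Y(t)$ so that, with probability $1-o(1)$, they differ by $o(1)$ uniformly on $[0,Cq]$. Both processes are uniformly bounded.

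Let $\mathcal F$ be the Fej\'er kernel, with Fourier transform $\max(1-|t|,0)$. Then
\[\mathcal F_L*\Sigma(\theta)=\frac1{2\pi L}\int W(\theta)W(\theta)^*\,d\mu,\qquad W(\theta)=\int_0^Le^{i\theta t}U_t\mathbf\Phi\,dt,\]
and the same formula relates $\widetilde\Sigma$ to $Y$. The Plancherel theorem and the Cauchy--Schwarz inequality give $\mathcal F_{Cq}*(\Sigma-\widetilde\Sigma)\to0$ in $L^1(\R)$. For $K\in L^1(\R)$, the norm $\|K_q-K_q*\mathcal F_{Cq}\|_{L^1}$ does not depend on $q$ and tends to zero as $C\to\infty$. Consequently
\begin{equation}\label{comp}
K_q*(\Sigma-\widetilde\Sigma)\to0\ \text{ in }L^1(\R)\quad\text{for every }K\in L^1(\R).
\end{equation}

Put $\theta_m=2\pi m/q$. We also need that, for each $k$,
\begin{equation}\label{gen}
\sum_m|c_{k,m}|^2\delta_{\theta_m}\to\sigma\quad\text{weakly}.
\end{equation}
Since $\tau_k/q\to1$, we may replace $\theta_m$ by $2\pi m/\tau_k$. The Fourier transform at $t$ is then, up to $o(1)$, the average of $\mathbf\Phi^*\,U_t\mathbf\Phi$ along the orbit of $(x_k,0)$ of length $\tau_k$. This is a Birkhoff sum of length $q$ of a Riemann integrable function on $\T$, divided by $\tau_k$. It tends to $\int\mathbf\Phi^*\,U_t\mathbf\Phi\,d\mu$, which proves (\ref{gen}).

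\smallskip
{\em Step 3: steps of rank one.} Let $\mathcal Y$ be the set of values $F(v_k\pm)$, $1\le k\le r$. Form a graph on $\mathcal Y$ by joining $F(v_k-)$ to $F(v_k+)$ for each $k$. By the assumption on the $D_k$, this graph has no loops, multiple edges or cycles. So it has a vertex $y_0$ of degree one. Then $y_0$ is an endpoint of exactly one of the intervals $F(V_k)$, say of $F(V_{k_0})$.

Let $0<\eta<1$ and let $I\not\ni0$ be a compact interval such that
\begin{equation}\label{nonres}
\operatorname{dist}(\theta(y-y_0),2\pi\Z)>3\eta\quad\text{for all }\theta\in I,\ y\in\mathcal Y\setminus\{y_0\}.
\end{equation}
As $\eta$ varies, the interiors of such intervals cover $\R$ up to a countable set. Take $K=b'$, where $b\ge0$ is smooth, is supported in $(-\eta,\eta)$ and has integral $1$.

Only those $m$ for which $\theta_m$ is within $O(1/q)$ of $I$ contribute to $K_q*\widetilde\Sigma$ on $I$. For these $m$ the measure $\nu_{k,m}$ has density $(1+O(1/q))\,q/|\theta_mS|$ on an interval. The ends of this interval are the points $2\pi m/(q+y)$, where $y$ is an endpoint of $F(V_k)$, and
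\[q\cdot\frac{2\pi m}{q+y}=2\pi m-\theta_my+O(1/q).\]
Hence by (\ref{comp}), up to $o(1)$ in $L^1(I)$,
\begin{equation}\label{steps}
K_q*\Sigma(\theta)=\sum_{k,m}\ \sum_{y\in\partial F(V_k)}\pm\frac{c_{k,m}c_{k,m}^*}{|\theta_mS|}\;q\,b(q\theta-2\pi m+\theta_my).
\end{equation}
By (\ref{nonres}), for large $n$ each bump with $y=y_0$ has support disjoint from those of all the other bumps. Let $\Theta_n$ be the intersection of $I$ with the union of the supports of the bumps with $y=y_0$. On $\Theta_n$ the right side of (\ref{steps}) has rank at most one, which gives condition (a) of Lemma~\ref{crit} for rank one. Taking traces and using (\ref{gen}), we get for continuous $g\ge0$ supported in $I$
\[\int_{\Theta_n}g\,|K_q*\sigma|\,d\theta=\sum_m\frac{g(\theta_m)}{|\theta_mS|}|c_{k_0,m}|^2+o(1)\longrightarrow\int\frac{g(\theta)}{|\theta S|}\,d\sigma.\]
This is condition (b). Hence $\rank M\le1$ $\sigma$--a.e.
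\end{proof}

\begin{Prop}\label{bdd}
Suppose that $\alpha$ has bounded partial quotients and that along a subsequence
\[\xi_j=\xi_1+k_j\alpha+\delta_j,\qquad k_j=k_j(n)=o(q_n),\qquad \delta_j=\delta_j(n)=o(1/q_n),\]
with $k_j\in\Z$, for $j=1,\ldots,p$. Then $T^f$ has simple spectrum.
\end{Prop}
\begin{proof}
We use the notation of Section~\ref{secmult} with $N=q_n$. Put $k=1+\max_j|k_j|$ and $y=T^{-k}\xi_1$, so that $T^{-k-k_j}\xi_j=y+\delta_j$. Remove the first $k+k_j=o(N)$ terms of $B_\psi(\xi_j)$. By (\ref{sieve}),
\[\|B_\psi(\xi_j)-\gamma_jB_\psi(y+\delta_j)\|_2=o(\sqrt N),\]
where $\gamma_j=\gamma_j(\theta)$ does not depend on $\psi$ and $|\gamma_j|\le1$.

Fix $C$ and let $1\le l\le CN$. If $\xi_{j'}$ lay between $T^{-l}y$ and $T^{-l}y+\delta_j$, we would have $\|(l+k+k_{j'})\alpha\|=o(1/N)$. For large $n$ this is impossible, because $\alpha$ has bounded partial quotients. By Lemma~\ref{dk}(ii), the numbers $\vep_l=f^{(l)}(T^{-l}y+\delta_j)-f^{(l)}(T^{-l}y)$ therefore tend to zero uniformly in $l\le CN$.

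Expand $e^{iz\vep_l}$ in a power series and apply (\ref{sieve}) to each power. The terms with $l\le CN$ then contribute $o(\sqrt N)$ to $\|B_\psi(y+\delta_j)-B_\psi(y)\|_2$. The other terms contribute $O(e^{-aC}\sqrt N)$. Thus
\[\|B_\psi(\xi_j)-\gamma_jB_\psi(y)\|_2=o(\sqrt N).\]
By (\ref{sqrt}) we may replace $B_\psi(\xi_j)$ by $\gamma_jB_\psi(y)$ in Proposition~\ref{finrank}, and the resulting matrix has rank at most one. The weak limit in Proposition~\ref{known} can be taken along a further subsequence of any given one, since $P$ is just a limit of the distributions of the bounded functions $f^{(q_n)}-q_n$. We conclude as in the proof of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
(i) Choose a subsequence along which $q_n\alpha_n\to0$ and all $q_n\xi_j$ converge. The numbers $D_k$ are sums of jumps over disjoint non--empty sets of indices, so Proposition~\ref{unb} applies.

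(ii) We use the theorem of Duffin and Schaeffer \cite{DS}, in which $\phi$ is Euler's function. It states that if $\vartheta\ge0$, $\sum\vartheta(q)=\infty$ and
\[\limsup_{Q\to\infty}\ \sum_{q\le Q}\vartheta(q)\frac{\phi(q)}q\Big/\sum_{q\le Q}\vartheta(q)>0,\]
then for a.e.\ $\alpha$ infinitely many reduced fractions $m/q$ satisfy $|q\alpha-m|<\vartheta(q)$.

For $0<\vep<1/2$ put $\vartheta(q)=\vep/q$ if $\max_j\|q\xi_j\|<\vep$, and $\vartheta(q)=0$ otherwise. The support of $\vartheta$ has positive density and $q/\phi(q)$ has bounded averages, so the theorem applies. By Legendre's criterion the fractions obtained are convergents. Hence for a.e.\ $\alpha$ there is a subsequence along which $q_n\alpha_n\to0$ and $q_n\xi_j\to0$ for all $j$. Proposition~\ref{unb} applies with $r=1$ and $D_1=S$.

(iii) If $\alpha$ has unbounded partial quotients, fix a subsequence with $q_n\alpha_n\to0$. By Weyl's theorem, for a.e.\ $(\xi_j)$ the points $(q_n\xi_j)_j$ along it are dense in $\T^p$. We conclude as in (ii).

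If $\alpha$ has bounded partial quotients, let $0<\vep<1/4$. Let $E_\vep$ be the set of points of $\T^{p-1}$ all of whose coordinates lie in $\bigcup_{|k|\le\vep q_n}[k\alpha-\vep/q_n,k\alpha+\vep/q_n]$ for infinitely many common $n$. Its measure is at least $\vep^{2(p-1)}$. The set $E_{2\vep}$ contains all translates of $E_\vep$ by the dense group $(\Z\alpha)^{p-1}$, so it has full measure. Hence $(\xi_j-\xi_1)_{j\ge2}\in\bigcap_\vep E_\vep$ for a.e.\ $(\xi_j)$, and Proposition~\ref{bdd} applies.
\end{proof}

\section{Mild mixing}\label{secmm}
As in \cite{FL1}, we use the linear divergence of nearby orbits caused by $S\ne0$. We apply it directly to a rigid function, in the manner of the Mautner phenomenon.

\begin{Prop}\label{mm}
Every von Neumann flow is mildly mixing.
\end{Prop}
\begin{proof}
Suppose that $U_{t_n}\Psi\to\Psi$ and $t_n\to+\infty$. The same convergence holds for truncations of $\Psi$ and for their averages along the flow. So we may assume that $\Psi$ is bounded and uniformly Lipschitz along orbits.

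Fix $0<\vep<1/(2p)$ and put $h=h_n=\vep/t_n$. Let $E_n$ be the set of $x\in\T$ for which the arcs $[T^lx,T^lx+h]$, $0\le l\le2t_n$, contain no discontinuity of $f$. Its measure is at least $1-2p\vep-o(1)$, and the measure of $E_n\triangle TE_n$ tends to zero. By ergodicity of $T$ we may assume that $\mathbf 1_{E_n}$ converges weakly to a positive constant.

For $z=(x,s)$ define $m=m_n(z)$ by $f^{(m)}(x)\le s+t_n<f^{(m+1)}(x)$. Then $m/t_n\to1$ uniformly. Outside a set of measure $o(1)$ we have
\[T^f_{t_n}H_hz=T^f_{-r_n(z)}H_hT^f_{t_n}z,\qquad r_n(z)=f^{(m)}(x+h)-f^{(m)}(x).\]
If $x\in E_n$, then $r_n(z)=\int_x^{x+h}(f')^{(m)}$. Approximating $f'$ in $L^1$ by continuous functions, we see that $\max_{l\le2t_n}|(f')^{(l)}-lS|$ has integral $o(t_n)$. Hence $\mathbf 1_{E_n}(x)(r_n(z)-S\vep)\to0$ in measure.

Write $\approx$ between two functions of $z$ if their difference, multiplied by $\mathbf 1_{E_n}(x)$, tends to zero in measure. For every measurable $\Phi$ we have $\Phi\circ H_h\to\Phi$ in measure, and both $H_h$ and the flow preserve measure. Therefore
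\[\Psi(z)\approx\Psi(H_hz)\approx\Psi(T^f_{t_n}H_hz)\approx\Psi(T^f_{-S\vep}H_hT^f_{t_n}z)\approx\Psi(T^f_{-S\vep}T^f_{t_n}z)\approx\Psi(T^f_{-S\vep}z).\]
Thus $\int\mathbf 1_{E_n}|\Psi-U_{-S\vep}\Psi|\,d\mu\to0$, and so $U_{-S\vep}\Psi=\Psi$. This holds for all small $\vep$. Since the flow is ergodic, $\Psi$ is constant.
\end{proof}

\section{Minimal self--joinings}\label{secmsj}
Assume that $d_1,\ldots,d_p$ are linearly independent over $\Q$, and let $\rho\neq\mu\otimes\mu$ be an ergodic self--joining of order two. For $\zeta=((x,s),(y,s'))$ put $\zeta_t=(T^f_t\times T_t^f)\zeta$, and let $x_t,y_t\in\T$ be the base coordinates of $\zeta_t$. Define
\[\Delta_m(t)=f^{(m)}(x_t)-f^{(m)}(y_t).\]
Following an idea of \cite{FL2}, we compare a typical pair with its image after $m$ returns to the base.

\begin{Lemma}\label{gap}
For $\rho$--a.e.\ $\zeta$ and all $0<\vep<C$, the measure of
\[\{t\in[0,L]:\vep\le|\Delta_m(t)|\le C\}\]
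is $o(L)$ as $\|m\alpha\|\to0$ with $m\ge1$, uniformly in $L\ge m$.
\end{Lemma}
\begin{proof}
The functions $U_t(\varphi\otimes\chi)$ span an invariant space $\mathcal C$ which is separable in the supremum norm and dense in $L^2(\mu)$. Let $\Omega$ be the set of points which are generic for $\rho$ with respect to $\mathcal C\otimes\mathcal C$. Then $\rho(\Omega)=1$. If both $\zeta$ and $(Id\times T^f_r)\zeta$ belong to $\Omega$, then $\rho$ is $Id\times T^f_r$--invariant. For $r\ne0$ the map $T^f_r$ is ergodic, and we would get $\rho=\mu\otimes\mu$. Hence $r=0$.

Given $\eta>0$, choose a compact set $Z\subset\Omega$ with $\rho(Z)>1-\eta$. We may require that $Z$ lie in the interior of $\T^f\times\T^f\subset(\T\times\R)^2$ and that its base coordinates avoid the orbits of the $\xi_j$. Every $f^{(l)}$ is continuous at these base coordinates. By compactness and the previous paragraph, for all sufficiently small $|h|$,
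\begin{equation}\label{excl}
(z,z')\in Z,\quad\vep\le|r|\le C\quad\Longrightarrow\quad(H_hz,T_r^fH_hz')\notin Z.
\end{equation}

Now let $h\equiv m\alpha\pmod1$ be small. If $\zeta_t=(z,z')\in Z$, then
\[\zeta_{t+f^{(m)}(x_t)}=(H_hz,T^f_{\Delta_m(t)}H_hz').\]
On $\{t:\zeta_t\in Z\}$ the map $t\mapsto t+f^{(m)}(x_t)$ is an injective piecewise translation. By (\ref{excl}), the measure in the lemma is at most twice the measure of
\[\{0\le t\le(1+\sup f)L:\zeta_t\notin Z\}.\]
Since $L\ge m\to\infty$, it remains to apply the ergodic theorem to a sequence of sets $Z$ with $\eta\to0$.
\end{proof}

Fix $\zeta$ as in Lemma~\ref{gap} and put $\beta=y-x$.

\begin{Lemma}\label{near}
$\|q_n\beta\|\to0$.
\end{Lemma}
\begin{proof}
Let $L\in\{q_n,q_{n+1}\}$. The functions $\Delta_{q_n}$ are uniformly bounded by Lemma~\ref{dk}(i). So Lemma~\ref{gap} gives $\int_0^L|\Delta_{q_n}(t)|\,dt=o(L)$.

For $t\in[0,L]$ we have $x_t=T^lx$ and $y_t=T^{l'}y$, with $l,l'=t+o(L)$ uniformly. The increments of the sequence $l\mapsto f^{(q_n)}(T^lx)$ are $f(T^lx+\alpha_n)-f(T^lx)$. By (\ref{count}), the variation of this sequence over $0\le l\le2q_{n+1}$ is $O(1)$. The same is true for $y$. Therefore
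\begin{equation}\label{disc}
\sum_{l<L}|f^{(q_n)}(T^lx)-f^{(q_n)}(T^ly)|=o(L).
\end{equation}

Let $e_n(l)\in\R^p$ have coordinates $f_j^{(q_n)}(T^lx)-f_j^{(q_n)}(T^ly)$. These coordinates are congruent to $-q_n\beta$ modulo $1$, and they are bounded by $4$. Put $d=(d_1,\ldots,d_p)$. By (\ref{dec}), Lemma~\ref{dk}(i) and (\ref{disc}), we have $\sum_{l<L}|d\cdot e_n(l)|=o(L)$.

Two distinct values of $e_n(\cdot)$ differ by an integer vector with coordinates bounded by $8$. By independence, their scalar products with $d$ differ by at least a fixed $\vep_0>0$. So for large $n$ there is a unique value $c_n$ of $e_n(\cdot)$ with $|d\cdot c_n|<\vep_0/2$. For both choices of $L$, it is taken for all but $o(L)$ of the indices $0\le l<L$.

Interchanging two sums gives $\sum_{l<q_{n+1}}e_n(l)=\sum_{l<q_n}e_{n+1}(l)$. Hence $q_{n+1}c_n=q_nc_{n+1}+o(q_{n+1})$, and so
\[c_n=\frac{q_n}{q_{n+2}}c_{n+2}+o(1).\]
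Since $(c_n)$ is bounded and $q_{n+2}\ge2q_n$, we get $c_n\to0$. The coordinates of $c_n$ are congruent to $-q_n\beta$, which proves the lemma.
\end{proof}

If $\alpha$ has unbounded partial quotients, then uncountably many $\beta$ satisfy the conclusion of Lemma~\ref{near}. To exclude them we use times between $q_n$ and $2q_{n+1}$.

\begin{Lemma}\label{orbit}
$\beta\in\Z\alpha$ modulo $1$.
\end{Lemma}
\begin{proof}
Regard $\beta$ as a real number and write $q_n\beta=r_n+\vep_n$, with $r_n\in\Z$ and $\vep_n\to0$. Choose integers $k_n,l_n$ such that $k_np_\iota+l_nq_\iota=r_\iota$ for $\iota=n-1,n$, and put $\delta_n=\beta-k_n\alpha-l_n$. Then
\[q_\iota\delta_n+\alpha_\iota k_n=\vep_\iota\quad\text{for }\iota=n-1,n.\]
This system has determinant $\pm1$. Solving it gives $k_n=o(q_n)$ and $\delta_n=o(1/q_n)$.

Suppose that $\beta\notin\Z+\Z\alpha$. Then $k_{n+1}\ne k_n$ for infinitely many $n$. For large such $n$ we have $|\delta_n-\delta_{n+1}|\ge|\alpha_n|$, hence $|\delta_n|\ge1/(3q_{n+1})$. We restrict ourselves to these $n$ and write $q=q_n$, $q'=q_{n+1}$, $k=k_n$, $\delta=\delta_n$. Since $q\delta\to0$, we can choose a positive multiple $m$ of $q$ with $m|\delta|\to1/2$. For large $n$,
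\[m\le L:=2q',\qquad\|m\alpha\|\le2/q.\]

Let $t\in[0,L]$, $x_t=T^lx$ and $y_t=T^{l'}y$. Recall that $y=T^kx+\delta$. Applying (\ref{count}) at scale $q'$ to the variation measure of $f$, we get
\[f^{(l)}(x)=f^{(l')}(y)+O(1)=f^{(l')}(T^kx)+O(q'|\delta|)=f^{(l'+k)}(x)+O(|k|+q'|\delta|).\]
Since $f\ge a$ and $q'|\delta|\ge1/3$, the integer $\kappa=l'+k-l$ is $o(qq'|\delta|)$, uniformly in $t$. Now $y_t=x_t+\kappa\alpha+\delta$, which has two consequences. First,
\begin{equation}\label{halfint}
m(y_t-x_t)\equiv m\delta+\kappa\frac mq\alpha_n\equiv\frac12+o(1)\pmod1.
\end{equation}
Second, reducing $\kappa$ modulo $q$ gives $y_t=T^{\kappa_0}x_t+\delta(t)$, with $0\le\kappa_0<q$ and $\delta(t)=O(|\delta|)$. Hence for every function $h$
\begin{equation}\label{split}
\begin{aligned}
h^{(m)}(x_t)-h^{(m)}(y_t)={}&\big[h^{(\kappa_0)}(x_t)-h^{(\kappa_0)}(x_t+m\alpha)\big]\\
&+\big[h^{(m)}(y_t-\delta(t))-h^{(m)}(y_t)\big].
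\end{aligned}
\end{equation}

Suppose that $h$ has bounded variation. The first bracket is $O(\var h)$ by (\ref{count}) at scale $q$. By (\ref{count}) at scale $q'$, the mean over $t\in[0,L]$ of the absolute value of the second bracket is
\[O\Big(\frac mL\,q'|\delta|\var h\Big)=O(\var h).\]
If $h\in C^1(\T)$, then both brackets tend to zero uniformly, because $h'$ has zero mean. Approximating $f_0$ in variation by such functions, we see that for $h=f_0$ the expression (\ref{split}) tends to zero in the mean over $[0,L]$.

For $h=f_j$, $j\ge1$, the expression (\ref{split}) is bounded in the mean. By (\ref{halfint}) it lies within $o(1)$ of $\frac12+\Z$. By (\ref{dec}) and Markov's inequality there is therefore a constant $C$ such that, for at least half of $t\in[0,L]$, the number $\Delta_m(t)$ lies within $o(1)$ of the finite set
\[\Big\{\sum_{j=1}^p\big(n_j+\tfrac12\big)d_j:\ n_j\in\Z,\ |n_j|\le C\Big\}.\]
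This set does not contain $0$, since the jumps are independent over $\Q$. This contradicts Lemma~\ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{msj}]
Mild mixing is Proposition~\ref{mm}. Assume that the jumps are independent over $\Q$, and let $\rho\neq\mu\otimes\mu$ be an ergodic self--joining of order two. By Lemma~\ref{orbit}, $\rho$--a.e.\ point has the form $(z,T^f_rz)$. The number $r$ is unique and invariant under the diagonal flow, so it is constant $\rho$--a.e. Thus $\rho$ is off--diagonal.

In an ergodic self--joining of higher order, any two coordinates are therefore either independent or related by a time map of the flow. Choosing one coordinate from each class of related ones, we get a pairwise independent self--joining. By Proposition~\ref{known}, $T^f_1$ is weakly mixing and has singular spectrum. Host's theorem \cite{Ho} states that every pairwise independent self--joining of such a transformation is the product measure. Hence $T^f$ has minimal self--joinings of all orders. The assertions on factors and on the centralizer follow from \cite{dJR}.
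\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{Ar}V.I.\ Arnold, {\em Topological and ergodic properties of closed $1$-forms with incommensurable periods}, Funct.\ Anal.\ Appl.\ {\bf 25} (1991), 81--90.
\bibitem{DS}R.J.\ Duffin, A.C.\ Schaeffer, {\em Khintchine's problem in metric Diophantine approximation}, Duke Math.\ J.\ {\bf 8} (1941), 243--255.
\bibitem{FL0}K.\ Fr\k{a}czek, M.\ Lema\'nczyk, {\em A class of special flows over irrational rotations which is disjoint from mixing flows}, Ergod.\ Th.\ Dynam.\ Sys.\ {\bf 24} (2004), 1083--1095.
\bibitem{FL1}K.\ Fr\k{a}czek, M.\ Lema\'nczyk, {\em On mild mixing of special flows over irrational rotations under piecewise smooth functions}, Ergod.\ Th.\ Dynam.\ Sys.\ {\bf 26} (2006), 719--738.
\bibitem{FL2}K.\ Fr\k{a}czek, M.\ Lema\'nczyk, {\em Smooth singular flows in dimension 2 with the minimal self-joining property}, Monatsh.\ Math.\ {\bf 156} (2009), 11--45.
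\bibitem{FLL}K.\ Fr\k{a}czek, M.\ Lema\'nczyk, E.\ Lesigne, {\em Mild mixing property for special flows under piecewise constant functions}, Discrete Contin.\ Dyn.\ Syst.\ {\bf 19} (2007), 691--710.
\bibitem{FW}H.\ Furstenberg, B.\ Weiss, {\em The finite multipliers of infinite ergodic transformations}, Lecture Notes in Math.\ {\bf 668}, Springer, Berlin, 1978, 127--132.
\bibitem{Gu}M.\ Guenais, {\em Une majoration de la multiplicit\'e spectrale d'op\'erateurs associ\'es \`a des cocycles r\'eguliers}, Israel J.\ Math.\ {\bf 105} (1998), 263--284.
\bibitem{He}M.\ Herman, {\em Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ.\ Math.\ IHES {\bf 49} (1979), 5--234.
\bibitem{Ho}B.\ Host, {\em Mixing of all orders and pairwise independent joinings of systems with singular spectrum}, Israel J.\ Math.\ {\bf 76} (1991), 289--298.
\bibitem{ILM}A.\ Iwanik, M.\ Lema\'nczyk, C.\ Mauduit, {\em Piecewise absolutely continuous cocycles over irrational rotations}, J.\ London Math.\ Soc.\ (2) {\bf 59} (1999), 171--187.
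\bibitem{ILR}A.\ Iwanik, M.\ Lema\'nczyk, D.\ Rudolph, {\em Absolutely continuous cocycles over irrational rotations}, Israel J.\ Math.\ {\bf 83} (1993), 73--95.
\bibitem{dJR}A.\ del Junco, D.\ Rudolph, {\em On ergodic actions whose self-joinings are graphs}, Ergod.\ Th.\ Dynam.\ Sys.\ {\bf 7} (1987), 531--557.
\bibitem{KL}A.\ Kanigowski, M.\ Lema\'nczyk, {\em Spectral theory of dynamical systems}, arXiv:2006.11616.
\bibitem{KS}A.\ Kanigowski, A.V.\ Solomko, {\em On rank of von Neumann special flows}, arXiv:1608.05596.
\bibitem{KaSt}A.B.\ Katok, A.M.\ Stepin, {\em Approximations in ergodic theory}, Russian Math.\ Surveys {\bf 22} (1967), no.~5, 77--102.
\bibitem{Ko}A.V.\ Kochergin, {\em On the absence of mixing in special flows over the rotation of a circle and in flows on a two-dimensional torus}, Soviet Math.\ Dokl.\ {\bf 13} (1972), 949--952.
\bibitem{MV}H.L.\ Montgomery, R.C.\ Vaughan, {\em Hilbert's inequality}, J.\ London Math.\ Soc.\ (2) {\bf 8} (1974), 73--82.
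\bibitem{vN}J.\ von Neumann, {\em Zur Operatorenmethode in der klassischen Mechanik}, Ann.\ of Math.\ (2) {\bf 33} (1932), 587--642.
\end{thebibliography}
\normalsize
\end{document}
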